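\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks[4]

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[The optimal upper bound for anti-canonical volumes]{The optimal upper bound for anti-canonical volumes of singular Fano threefolds}
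\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real number $0<\eps\le 1$, we determine the largest anti-canonical volume of an $\eps$-lc Fano $3$-fold, and we prove that only weighted projective spaces $\bP(1,1,a,b)$ attain it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties in this paper are defined over $\mathbb{C}$.

A \emph{Fano} variety is a normal projective variety with ample anti-canonical divisor. By Birkar's theorem \cite{Bir21}, the $\eps$-lc Fano varieties of a given dimension are bounded, so their anti-canonical volumes have a maximum. For surfaces, Jiang \cite{Jiang13} computed it for every $\eps$.

For $\eps$-klt Fano $3$-folds with $\eps<\frac13$, Jiang and Zou \cite{JZ} proved the bound $3200/\eps^4$, improving on \cite{Lai16, Jiang21, Bir22}. The exponent is best possible by an example of Ambro \cite{Ambro}. Bie, Du and Yu \cite{BDY} have since found the best exponent in all dimensions, with an unspecified constant. Exact values in dimension $3$ appear in the literature in two situations. For canonical Fano $3$-folds the maximum is $72$, by Jiang, Zhang and Zou \cite{JZZ}, after \cite{Prok05, JLL}. For toric varieties with $1/\eps\in\bZ$, it was found by Zou \cite{Zou}.

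We determine the maximum for all Fano $3$-folds and all real $\eps\in(0,1]$. Put
$$
V(\eps)=\max\frac{(a+b+2)^3}{ab},
$$
where the maximum is over the integers $1\le a\le b$ such that
\begin{equation}\label{eq:RT}
2t+\{at\}+\{bt\}\ge\eps\quad\text{for all positive } t\in\tfrac1a\bZ\cup\tfrac1b\bZ .
\end{equation}
Here $\{\cdot\}$ is the fractional part. Condition \eqref{eq:RT} says that $\bP(1,1,a,b)$ is $\eps$-lc. It forces $a\le 8/\eps^2$ and $b\le(a+2)/\eps$ (Lemma~\ref{lem:mink}), so $V(\eps)$ is given by a finite elementary computation.

\begin{thm}\label{mainthm}
Let $0<\eps\le1$ be a real number and let $X$ be an $\eps$-lc Fano $3$-fold. Then
$$(-K_X)^3\le V(\eps).$$
Equality holds if and only if $X\simeq\bP(1,1,a,b)$ for a pair $(a,b)$ attaining the maximum in the definition of $V(\eps)$.
\end{thm}

Nothing is assumed about the Picard rank or $\bQ$-factoriality of $X$. The step function $V$ has the following size.

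\begin{prop}\label{prop:size}
For $0<\eps\le 1$,
$$V(\eps)\le\frac{2(1+\eps)^2(1+\eps+\eps^2)^2}{\eps^4},$$
with equality if and only if $1/\eps\in\bZ$. Moreover, $V(\eps)=2\eps^{-4}+O(\eps^{-3})$ as $\eps\to0$.
\end{prop}

The bound of \cite{JZ} is stated for varieties \emph{of $\eps$-Fano type}, meaning that $(X,B)$ is $\eps$-klt and $-(K_X+B)$ is ample for some effective $\bR$-divisor $B$. We obtain the optimal bound for this class as well.

\begin{cor}\label{cor:FT}
Let $0<\eps<1$. The maximum of $\Vol(X,-K_X)$ over all $3$-folds $X$ of $\eps$-Fano type is attained by an $\eps$-klt space $\bP(1,1,a,b)$. In particular, it is less than $7.5/\eps^4$ when $\eps<\frac13$.
\end{cor}

\begin{example}\label{ex:72}
For $\eps>\frac45$ we have $V(\eps)=72$, attained only by $\bP(1,1,1,3)$ and $\bP(1,1,4,6)$ (Remark~\ref{rem:72}). So the bound $72$ for canonical Fano $3$-folds remains true for $\frac45$-klt ones. It fails for the $\frac45$-lc space $\bP(1,1,5,7)$, whose volume is $78.4$.
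\end{example}

\begin{remark}
Several ingredients come from earlier work. The reduction to three kinds of fibrations is that of \cite{JZ21, JZ}. The use of connectedness to find singular anti-canonical divisors on a fiber goes back to \cite{Jiang21}, and the integration over slices of a conic bundle follows \cite{JZZ}. Lemma~\ref{lem:mink}(2) is a case of the product-sum inequalities of \cite{Averkov, Zou}.

The main case is a fibration over $\bP^1$ with general fiber $F$. In \cite{JZ} the volume is bounded by a multiple of a volume on $F$ divided by a threshold on $F$, and the two are estimated separately. We instead estimate one integral attached to a divisor $E$ over $F$ (Theorem~\ref{thm:surface}). To reach the exact value of a step function we also need integrality, which comes from the following alternative.
\begin{enumerate}
\item If some member of $|-K-\frac32F|_\bQ$ is klt on $F$, then a base curve of the pencil on another model provides a divisor $E$ and an integer $g$ (Claim~\ref{claim:g}). When the volume is large, this leads to an $\eps$-lc space $\bP(1,1,a,b)$ whose volume is at least that of $X$.
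\item Otherwise the volume estimate improves by a factor $\frac34$. This is enough to pay for rounding real weights to integers (Proposition~\ref{prop:round}).
\end{enumerate}
\end{remark}

\section{Preliminaries}
Our terminology is that of \cite{KM}.

\subsection{Singularities of pairs}
A \emph{sub-pair} $(Y,\Delta)$ is a normal variety with an $\bR$-divisor such that $K_Y+\Delta$ is $\bR$-Cartier. It is a \emph{pair} if $\Delta\ge0$. We write $A(E,Y,\Delta)$ for the log discrepancy of a prime divisor $E$ over $Y$. The sub-pair is \emph{$\eps$-lc} (resp.\ \emph{$\eps$-klt}) if all log discrepancies are at least $\eps$ (resp.\ greater than $\eps$).

Suppose that $Y$ is projective and $K_Y+\Delta\sim_\bQ0$. We then abbreviate $A(E,Y,\Delta)$ to $A(E,\Delta)$. The \emph{trace} of $\Delta$ on a normal projective variety $S$ birational to $Y$ is
$$\Delta_S=\sum_{E\subset S}(1-A(E,\Delta))E.$$
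It satisfies $K_S+\Delta_S\sim_\bQ0$, and $(S,\Delta_S)$ has the same log discrepancies as $(Y,\Delta)$.

We use adjunction and inversion of adjunction as in \cite[\S4.1]{Kol13}. We also use the connectedness theorem \cite[Theorem~17.4]{Kol92}: the non-klt locus of a projective pair $(Y,\Delta)$ is connected if $-(K_Y+\Delta)$ is nef and big.

\subsection{Varieties of Fano type}
A projective variety $Y$ is \emph{of Fano type} if there is a klt pair $(Y,\Delta)$ with $\Delta$ big and $K_Y+\Delta\sim_\bQ0$. This property is preserved by birational contractions, and by extracting divisors $E$ with $A(E,Y,0)\le1$.

If $Y$ is also $\bQ$-factorial, then it is a Mori dream space \cite[Corollary~1.3.2]{BCHM}. So we can run an MMP for any divisor, section rings are finitely generated, and a pseudo-effective $\bQ$-divisor is $\bQ$-linearly equivalent to an effective one.

Divisors of log discrepancy at most $1$ over a klt pair can be extracted \cite[Corollary~1.4.3]{BCHM}. In particular, a klt variety has a $\bQ$-factorial \emph{terminalization}, which extracts only such divisors.

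\subsection{Volumes}
Let $D$ be a big $\bQ$-Cartier $\bQ$-divisor on a projective $3$-fold $Y$, and let $T$ be an irreducible general member of a free linear system. Put $\tau=\sup\{s\mid D-sT\text{ is big}\}$. By \cite[Corollary~C]{LM},
\begin{equation}\label{eq:slice}
\Vol(Y,D)=3\int_0^\tau\Vol_{Y|T}(D-sT)\,ds .
\end{equation}
The restricted volume $\Vol_{Y|T}$ is the volume of the linear series cut out on $T$. The integrand is continuous on $[0,\tau)$. If $D$ is nef, its value at $0$ is $D^2\cdot T$.

\subsection{Weighted projective spaces}
We recognize weighted projective spaces through a standard restriction sequence (cf.\ \cite{HW}).

\begin{lem}\label{lem:cone}
Let $Y$ be a Fano variety of dimension $n$, and let $D$ be an ample $\bQ$-Cartier prime divisor such that $(Y,D)$ is plt. Let $D'\sim D$ be a Weil divisor not having $D$ as a component, and put $\Gamma=D'|_D$. Suppose that $\bigoplus_{m\ge0}H^0(D,\lfloor m\Gamma\rfloor)$ is a polynomial ring with generators of degrees $w_1,\dots,w_n$. Then
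$$(Y,D)\simeq(\bP(1,w_1,\dots,w_n),\{z_0=0\}).$$
\end{lem}
\begin{proof}
The sheaves $\OO_Y(mD)$ are Cohen--Macaulay \cite[Corollary~5.25]{KM}. So $\OO_Y(mD)/\OO_Y((m-1)D)$ is reflexive of rank one on the normal variety $D$. Transversally to a codimension one point of $D$, the pair is a cyclic quotient of $(\mathbb{A}^2,\{x=0\})$. Taking invariants shows that restriction identifies this sheaf with $\OO_D(\lfloor m\Gamma\rfloor)$.

Let $z_0$ be the section defining $D$. By Kawamata--Viehweg vanishing, the quotient of $R=\bigoplus_{m\geq 0} H^0(Y,mD)$ by $z_0$ is the given polynomial ring. So $R$ is generated by $n+1$ elements of degrees $1,w_1,\dots,w_n$. They are algebraically independent because $\dim R=n+1$.
\end{proof}

\section{Estimates for the function $V(\eps)$}
In this section we compare $V(\eps)$ with the bounds that will arise from geometry. Fix $0<\eps\le1$ and put
$$
\Psi(a,b)=\frac{(a+b+2)^3}{ab},\quad G(x)=\frac{(1+x)^3}{x^2},\quad v_0=\max\Big\{9,\frac{2(1+\eps)^2}{\eps}\Big\}.
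$$
The function $G$ decreases on $(0,2]$ and increases afterwards. As $G(4)<G(1)$, we have $G(x)\le G(\eps)$ for $\eps\le x\le4$.

\subsection{Admissible weights}
\begin{definition}
For real numbers $0<a\le b$, write $h=a+b+2$ and $x=(a+2)/b$. We call $(a,b)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\max\Big\{\frac{m_1h}{b},\frac{m_2h}{a}\Big\}-m_1-m_2\ge\eps
\end{equation}
for every nonzero $m=(m_1,m_2)\in\bZ_{\ge0}^2$.
\end{definition}

For integers $a\le b$, admissibility is equivalent to \eqref{eq:RT}. Indeed, for a given value $t$ of $\max\{m_1/b,m_2/a\}$, the left side of \eqref{eq:adm} is smallest at $m=(\lfloor bt\rfloor,\lfloor at\rfloor)$, where it equals $2t+\{at\}+\{bt\}$. In turn, \eqref{eq:RT} says that the singularities $\frac1b(1,1,a)$ and $\frac1a(1,1,b)$ of $\bP(1,1,a,b)$ are $\eps$-lc. The anti-canonical volume of this space is $\Psi(a,b)$.

\begin{lem}\label{lem:mink}
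Let $(a,b)$ be admissible. Then the following hold:
\begin{enumerate}
\item $x\ge\eps$ and $\Psi(a,b)=\frac{(a+2)^2}{a}G(x)$;
\item $D:=2h/(ab)\ge\eps^2$; in particular $a\le 8/\eps^2$ if $b\geq 1$;
\item if $a\ge2$ and $0<x_0\le x\le(1+\eps^2)/x_0$, then
$$\Psi(a,b)\le\Phi(x_0):=\frac{2(1+x_0)^2(1+x_0+\eps^2)^2}{x_0^2\eps^2}.$$
\end{enumerate}
\end{lem}
\begin{proof}
For (1), take $m=(1,0)$. The formula is a direct computation.

The left side of \eqref{eq:adm} is the maximum of the linear forms $xm_1-m_2$ and $\frac{b+2}{a}m_2-m_1$, whose determinant is $D$. If $D<\eps^2$, Minkowski's theorem gives a nonzero $m\in\bZ^2$ at which both have absolute value less than $\eps$. The first form shows that $m_1m_2\ge0$, so $m$ or $-m$ violates \eqref{eq:adm}. This proves (2).

For (3), we have
$$\Psi(a,b)=\frac{2(1+x)^2(1+x+D)^2}{x^2D},\qquad D=\frac{2(1+x)}{a}\le1+x .$$
The first expression decreases strictly in $D$ on $(0,1+x]$, so $\Psi(a,b)\le\Phi(x)$. Finally, $\Phi(x)$ is an increasing function of $x+(1+\eps^2)/x$.
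\end{proof}

\begin{example}\label{ex:family}
Let $n=\lfloor1/\eps\rfloor$, $a=\lfloor2(n+1)/\eps\rfloor$ and $b=n(a+2)$. Then $h/b=1+1/n$ and $h/a\ge n+1+\eps$. If $m_1>nm_2$, then $m_1/n-m_2\ge\eps$. Otherwise $(n+\eps)m_2-m_1\ge\eps$. So $(a,b)$ is admissible, and $\Psi(a,b)>(a+4)(n+1)^3/n$. For $n\ge2$ we have $(n+1)^3/n\ge27/2$, which gives
\begin{equation}\label{eq:27}
V(\eps)>\frac{27}{\eps^2}+40\qquad\text{for }\eps\le\tfrac12 .
\end{equation}
\end{example}

\begin{proof}[Proof of Proposition~\ref{prop:size}]
The claimed bound is $\Phi(\eps)$. Let $(a,b)$ be admissible and integral. If $a=1$, then $\Psi(a,b)\le9G(\eps)\le\Phi(\eps)$ because $1+\eps+\eps^2\ge3\eps$, and the second inequality is strict for $\eps<1$. If $a\ge2$, then $\eps\le x\le2$, and Lemma~\ref{lem:mink}(3) applies with $x_0=\eps$.

If $1/\eps\in\bZ$, Example~\ref{ex:family} gives equality. Conversely, equality with $\eps<1$ forces $x=\eps$ and $D=\eps^2$. Then $q=1/\eps$ is rational and $(2q)^2+2(2q)=2a$, so $2q$ is an even integer. The asymptotic formula follows from $\Phi(\eps)\geq V(\eps)\ge V(1/n)>2n^4$, where $n=\lfloor1/\eps\rfloor$.
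\end{proof}

\begin{remark}\label{rem:72}
For $\eps>\frac45$, the vectors $m=(1,0),(1,1),(2,1)$ leave only the integer pairs with $a\le2$ and $b\le a+2$, together with $(3,4)$, $(3,5)$ and $(4,6)$. This gives the first assertion of Example~\ref{ex:72}.
\end{remark}

\begin{lem}\label{lem:lower}
The number $V(\eps)\geq 72$ is strictly greater than each of the following:
\begin{enumerate}
\item $7.5\,G(\eps)$;
\item $8G(4/l)$, for every integer $l$ with $4\le l\le4/\eps$;
\item $\frac{24}{7}v_0(1+1/\eps)$;
\item $6v_0+\max\{16,\ 8/\eps+4/\eps^2\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $k=\lfloor3/\eps\rfloor\geq 3$. Then $(1,k)$ is admissible, so $V(\eps)\ge(k+3)^3/k$. Also $1/\eps<(k+1)/3$.

(1) We have $9G(\eps)<(k+4)^3/(k+1)$. So it suffices to show that
$$\frac{k(k+4)^3}{(k+1)(k+3)^3}<\frac65 .$$
For $3\le k\le7$ this is checked directly. For $k\ge8$ the left side is at most $(\frac{k+4}{k+3})^2\le(\frac{12}{11})^2$.

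(2) For $\eps\le\frac12$, use \eqref{eq:27} and $8G(\eps)\le27/\eps^2$. Otherwise $l=4,5,6,7$, and $8G(4/l)=(l+4)^3/(2l)$ is less than the value of $\Psi$ at the admissible pair $(1,3)$, $(5,7)$, $(1,4)$, $(1,5)$ respectively.

(3) If $v_0\neq9$, the number is $\frac{48}{7}G(\eps)$. If $v_0=9$, it is less than $\frac{72}{7}(k+4)\le12(k+3)\le(k+3)^3/k$.

(4) If $\eps<\frac12$, the number is $4/\eps^2+20/\eps+24+12\eps<7G(\eps)$. If $\eps\ge\frac12$, then $v_0=9$, and the number is less than $72$, $79$, $87$ for $k=3$, $k=4$, $k\ge5$ respectively.
\end{proof}

\subsection{Rounding real weights}
\begin{prop}\label{prop:round}
If $(a,b)$ is an admissible pair of real numbers with $a\ge1$, then $\frac34\Psi(a,b)<V(\eps)$.
\end{prop}
\begin{proof}
{\bf Case (1)}: $a\le5$. Then $x\le3$ and $(a+2)^2/a\le9.8$. So $\frac34\Psi(a,b)\le7.35\,G(\eps)<V(\eps)$.

\medskip
{\bf Case (2)}: $a>5$ and $x\le\frac23$. Put
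$$a'=\Big\lfloor\frac{2+x}{2+2x}\,a\Big\rfloor,\qquad b'=\Big\lfloor\frac{a'+2}{x}\Big\rfloor .$$
Then $b'\ge a'>\frac45a-1>3$ and $(a'+2)/b'\ge x$. Moreover,
$$\frac{b'+2}{a'}>\frac{a'+2+x}{a'x}\ge\frac{a+2+2x}{ax}=\frac{b+2}{a}.$$
So $(a',b')$ is admissible. As $\Psi(a',\cdot)$ increases on $[\frac{a'+2}{2},\infty)$, we get
\begin{align*}
\Psi(a',b')&>\Psi\Big(a',\frac{a'+2-x}{x}\Big)=G(x)\frac{(a'+2-\frac{x}{1+x})^3}{a'(a'+2-x)}\\
&\ge G(x)\frac{(a'+\frac{26}{15})^2}{a'}>G(x)\frac{(12a+11)^2}{45(4a-5)} .
\end{align*}
The middle inequality follows from the AM--GM inequality and $\frac{3x}{1+x}-x\le\frac8{15}$. The last term exceeds $\frac34\cdot\frac{(a+2)^2}{a}G(x)$, because
\begin{align*}
&4a(12a+11)^2-135(a+2)^2(4a-5)\\
&\qquad=9(2a-13)^2(a+1)+3a^2-29a+1179>0 .
\end{align*}

{\bf Case (3)}: $a>5$ and $x>\frac23$. Note that $x\le1+2/a<\frac75$. If $\eps\le\frac12$, then Lemma~\ref{lem:mink}(3) and \eqref{eq:27} give
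$$\tfrac34\Psi(a,b)\le\tfrac34\Phi(\tfrac23)=\frac{75(\frac53+\eps^2)^2}{8\eps^2}<\frac{27}{\eps^2}+40<V(\eps).$$
Suppose that $\eps>\frac12$. Then $(b+2)/a<\frac32+\frac5a<2+\eps$, so \eqref{eq:adm} with $m=(2,1)$ gives $x\ge\frac{1+\eps}2$. Since $\frac7{10}(1+\eps)<1+\eps^2$, Lemma~\ref{lem:mink}(3) yields
$$\tfrac34\Psi(a,b)\le\varphi(\eps):=\frac38\Big(\frac{3+\eps}{1+\eps}\Big)^2\Big(\frac3\eps+1+2\eps\Big)^2 .$$
The function $\varphi$ decreases on $(0,1]$. In each row of the following table, $(a',b')$ satisfies \eqref{eq:RT} on the whole interval, and the last entry comes from the left endpoint.
$$
\begin{array}{c|c|c|c}
\eps & (a',b') & \Psi(a',b')\ge & \varphi(\eps)<\\ \hline
(4/5,\,1] & (1,3) & 72 & 68\\
(3/4,\,4/5] & (5,7) & 78 & 73\\
(7/10,\,3/4] & (1,4) & 85 & 80\\
(5/8,\,7/10] & (7,10) & 97 & 93\\
(7/12,\,5/8] & (8,11) & 105 & 103\\
(9/16,\,7/12] & (5,12) & 114 & 109\\
(1/2,\,9/16] & (7,16) & 139 & 131
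\end{array}
$$
Hence $\varphi(\eps)<V(\eps)$.
\end{proof}

\section{An upper bound of volume integrals on surfaces}\label{sec:surface}
This section contains the geometric core of the proof. Fix $0<\eps<1$. Let $F$ be a smooth projective surface with $-K_F$ big, and let $\Omega$ be the set of effective $\bQ$-divisors $\Delta\sim_\bQ-K_F$. Assume that $(F,B)$ is $\eps$-lc for a given $B\in\Omega$.

Let $E$ be a prime divisor over $F$ and let $u\in\bR$. The sections of $-mK_F$ whose divisor $m\Delta$ satisfies $A(E,\Delta)\le u$ form a graded linear series. Denote its volume by $v_E(u)$. For $\alpha>0$ put
$$I(E,\alpha)=\frac6\alpha\int_{-\infty}^\alpha v_E(u)\,du,\qquad J(E)=\int_{-\infty}^0v_E(u)\,du .$$

A \emph{model} of $E$ is a pair $(S,E)$, where $S$ is a surface of Fano type birational to $F$, $E$ is a curve on $S$, and every other curve on $S$ is a curve on $F$. On a model we have
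\begin{equation}\label{eq:model}
\Delta_S\ge(1-A(E,\Delta))E\qquad\text{for all }\Delta\in\Omega .
\end{equation}
A model is \emph{standard} if it is isomorphic to $(\bP(1,i,j),\{z_0=0\})$ for coprime integers $i\le j$.

\begin{thm}\label{thm:surface}
Let $E$ be a prime divisor over $F$ and let $\alpha\ge A(E,B)$. Suppose that $A(E,\Delta_*)\le\frac12$ for some $\Delta_*\in\Omega$ with $(F,\Delta_*)$ klt.
\begin{enumerate}
\item We have $\frac34I(E,\alpha)<V(\eps)$.
\item Suppose that $2/\alpha\in\bZ$ and $I(E,\alpha)\ge V(\eps)$. Then there are a prime divisor $E'$ over $F$ with a standard model and a positive integer $p$ such that $A(E',\Delta)\le A(E,\Delta)/p$ for all $\Delta\in\Omega$ with $A(E,\Delta)\le\alpha$.
\end{enumerate}
\end{thm}

\subsection{Basic properties of the integral}
\begin{lem}\label{lem:I}
We have $\Vol(F,-K_F)\le v_0$. Moreover:
\begin{enumerate}
\item $I(E,\alpha)\le6v_0+6J(E)/\alpha$;
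\item $I(E,\alpha)\le\max\{6v_0,I(E,\alpha')\}$ for $0<\alpha'\le\alpha$;
\item if $\eta>0$, and $A(E',\Delta)\le\eta A(E,\Delta)$ for all $\Delta\in\Omega$, then $I(E,\alpha)\le I(E',\eta\alpha)$;
\item if $\alpha=A(E,B)$, and $A(E,\Delta)\ge-r$ for all $\Delta\in\Omega$, then $I(E,\alpha)\le4v_0(1+r/\alpha)$.
\end{enumerate}
\end{lem}
\begin{proof}
The rational surface $F$ has a birational morphism to $\bP^2$ or to a Hirzebruch surface $\mathbb{F}_e$ with $e\le2/\eps$. This gives the first bound, as in \cite{Jiang13}. So $v_E\le v_0$, and (1) and (2) follow. In (3) we have $v_E(u)\le v_{E'}(\eta u)$.

Assertion (4) is an inequality of Fujita's type (cf.\ \cite{Fujita}). On a smooth surface over $F$ containing $E$, let $M$ be the pullback of $B$ with its $E$-component removed. Then $v_E(\alpha-t)=\Vol(M-tE)$ for $t\geq 0$, and we may assume that $M$ is big. Consider an Okounkov body of $M$ for a flag starting with $E$ \cite[Theorem~6.4]{LM}. Its first coordinate has minimum $0$ and maximum at most $\alpha+r$. So its centroid has first coordinate at most $\frac23(\alpha+r)$, which means that
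$$\int_0^\infty\Vol(M-tE)\,dt\le\tfrac23(\alpha+r)\Vol(M).$$
Since $\Vol(M)\le v_0$, we get (4).
\end{proof}

By Lemmas~\ref{lem:I}(1) and \ref{lem:lower}(4),
\begin{equation}\label{eq:small}
6J(E)/\alpha\le\max\{16,\ 8/\eps+4/\eps^2\}\quad\Longrightarrow\quad I(E,\alpha)<V(\eps).
\end{equation}

\subsection{Plt models of Picard rank one}
If $(S,E)$ is a plt surface pair, the singular points of $S$ on $E$ are cyclic quotient points. When there are at most two, we denote their orders by $i\le j$, using the value $1$ for a missing point.

\begin{lem}\label{lem:adm}
Let $(S,E)$ be a plt surface pair such that $E\simeq\bP^1$ contains at most two singular points of $S$, and $k=ijE^2>0$. If the sub-pair $(S,(1-\alpha)E)$ is $\eps$-lc, then $(\frac{2i}{k\alpha},\frac{2j}{k\alpha})$ is admissible.
\end{lem}
\begin{proof}
On the minimal resolution, the preimage of $E$ is a chain of rational curves. Extend it at each end by a transversal curve germ. The divisors obtained by repeatedly blowing up nodes of this chain have log discrepancies that depend only on $\alpha$ and on the self-intersection numbers in the chain. So we may compute them on the toric surface with the same chain.

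Its fan has two cones $\langle w_1,w\rangle$ and $\langle w,w_2\rangle$, of indices $i$ and $j$, where $w$ corresponds to $E$. The value of $E^2$ gives $kw+jw_1+iw_2=0$. The log discrepancy function is linear on each cone, with values $1,\alpha,1$ at $w_1,w,w_2$. It is at least $\eps$ at every nonzero lattice point of the two cones.

Given a nonzero $m\in\bZ^2_{\ge0}$, put $t=\max\{m_1/j,m_2/i\}$. The lattice point
$$-m_1w_1-m_2w_2=tkw+(tj-m_1)w_1+(ti-m_2)w_2$$
lies in one of the cones. Hence $t(k\alpha+i+j)-m_1-m_2\ge\eps$, which is \eqref{eq:adm}.
\end{proof}

Let $(S,E)$ be a model with $\rho(S)=1$ and $-(K_S+E)$ ample. Write $-(K_S+E)\equiv rE$ and $d=rE^2$. By \eqref{eq:model}, $A(E,\Delta)\ge-r$ for all $\Delta\in\Omega$, and
\begin{equation}\label{eq:rank1}
v_E(u)\le(r+u)^2E^2\ \text{ for }u\ge-r,\qquad J(E)\le\tfrac13dr^2 .
\end{equation}

\begin{lem}\label{lem:plt}
Suppose in addition that $(S,E)$ is plt, and let $\alpha\ge A(E,B)$. Then $\frac34I(E,\alpha)<V(\eps)$. If $I(E,\alpha)\ge V(\eps)$, then $E$ contains at most two singular points of $S$, and either $\alpha>2i$ or $(S,E)$ is standard.
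\end{lem}
\begin{proof}
By adjunction $E\simeq\bP^1$, and it contains at most three singular points. If there are three, their orders are $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, and $d=\frac1n,\frac16,\frac1{12},\frac1{30}$ respectively. Since $E^2$ is at least the reciprocal of the least common multiple of the orders, $r\le2$. So $6J(E)/\alpha\le4/\eps$, and \eqref{eq:small} applies.

Suppose now that there are at most two singular points. Then $k=ijE^2$ is a positive integer and $r=(i+j)/k$. By \eqref{eq:model} for $B$ and Lemma~\ref{lem:adm}, the pair $(a,b)=(\frac{2i}{k\alpha},\frac{2j}{k\alpha})$ is admissible. We have $1+r/\alpha=h/2$, and \eqref{eq:rank1} gives
\begin{equation}\label{eq:Ipsi}
I(E,\alpha)\le hv=\frac{\Psi(a,b)}{k},\quad\text{where } v=(r+\alpha)^2E^2=\frac{h^2}{kab}.
\end{equation}

{\bf Step 1}. We show that $\frac34I(E,\alpha)<V(\eps)$.

By Lemma~\ref{lem:I}(2) we may assume that $\alpha=A(E,B)$. By Proposition~\ref{prop:round} we may assume that $a<1$. By Lemma~\ref{lem:lower}(3) it then suffices to prove that $I(E,\alpha)\le\frac{32}7v_0(1+1/\eps)$. If $v\le v_0$, this follows from \eqref{eq:Ipsi} and $h=(a+2)(1+1/x)\le3(1+1/\eps)$.

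Otherwise write $v_0=\lambda^2v$ with $0<\lambda<1$. From $v_E\le v_0$ and \eqref{eq:rank1},
$$I(E,\alpha)\le3hv\int_0^1\min\{\lambda^2,y^2\}\,dy=hv_0(3-2\lambda).$$
Together with Lemma~\ref{lem:I}(4), this gives
$$I(E,\alpha)\le hv_0\min\{2,3-2\lambda\}\le\tfrac87hv_0(2-\lambda^2).$$
Both $a/h$ and $b/h$ are at most $1/(1+\eps)$, and their product is at most $\lambda^2/v_0$. Hence
$$\frac2h=1-\frac ah-\frac bh\ge1-\frac1{1+\eps}-(1+\eps)\frac{ab}{h^2}\ge\frac{\eps}{1+\eps}\Big(1-\frac{\lambda^2}2\Big).$$
The required bound follows.

\medskip
{\bf Step 2}. We show that $I(E,\alpha)<V(\eps)$ if $k\ge2$ and $\alpha\le2i$.

Here $1/k\le\min\{\frac12,a\}$. If $a\ge1$, use \eqref{eq:Ipsi} and Proposition~\ref{prop:round}. If $a<1$ and $x\le4$, then
$$I(E,\alpha)\le\min\{\tfrac12,a\}\frac{(a+2)^2}{a}G(\eps)\le6.25\,G(\eps)<V(\eps).$$
If $a<1$ and $x>4$, then $b<\frac34$. So $6J(E)/\alpha\le(a+b)^3/(kab)\le8b^2<5$, and \eqref{eq:small} applies.

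\medskip
{\bf Step 3}. We show that $(S,E)$ is standard if $k=1$.

The $\bQ$-divisor $\Gamma$ of Lemma~\ref{lem:cone} has degree $1/(ij)$ on $E\simeq\bP^1$. It is integral away from two points $P_1,P_2$, where its denominators divide $i,j$ respectively. Hence $i$ and $j$ are coprime, $i\Gamma\sim\frac1jP_2$, and $j\Gamma\sim\frac1iP_1$. Let $y_1,y_2$ be the corresponding sections, of degrees $i,j$. Comparing divisors, every homogeneous element of $\bigoplus H^0(E,\lfloor m\Gamma\rfloor)$ is a constant times a product of factors $y_1$, $y_2$ and $y_1^j-cy_2^i$. So this ring is $\mathbb{C}[y_1,y_2]$, and Lemma~\ref{lem:cone} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:surface}}
We may assume that $A(E,\Delta_-)<0$ for some $\Delta_-\in\Omega$, since otherwise $J(E)=0$ and \eqref{eq:small} applies.

If $E$ is exceptional over $F$, extract it using $(F,\Delta_*)$. The trace of $\Delta_*$ is effective and contains $E$, so it is big, and the surface is of Fano type. Now contract negative curves other than $E$ for as long as possible. We reach a model $(S,E)$. If $\rho(S)>1$, an extremal ray not containing $E$ defines a $\bP^1$-fibration for which $E$ is horizontal. If $\rho(S)=1$, then $-(K_S+E)$ is ample, by \eqref{eq:model} for $\Delta_-$.

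\medskip
{\bf Case (1)}: $S$ has a $\bP^1$-fibration for which $E$ is horizontal.

The trace of $\Delta_-$ has degree $2$ on a general fiber $f$, so $E$ is a section. Take the minimal resolution of $S$, and contract in each fiber all components except the one meeting $E$. We obtain a Hirzebruch surface on which $E$ is a section. Write $E^2=-e$ there.

If $u=A(E,\Delta)\le1$, then $\Delta_S$ is effective, and hence so is the trace of $\Delta$ on the Hirzebruch surface. Removing its $E$-component leaves an effective divisor in the class
$$M_u=(1+u)E+(e+2)f .$$
So $M_u\cdot E=2-eu\ge0$ for such $\Delta$. Also $v_E(u)\le\Vol(M_u)$ for all $u\le1$.

If $e\le0$, then $E$ is nef. For $-1\le u\le0$ with $M_u$ big, the Hodge index theorem gives $\Vol(M_u)\le2(M_u\cdot E)(M_u\cdot f)\le4(1+u)$. So $J(E)\le2$, and \eqref{eq:small} applies.

If $e\ge1$, put $\alpha'=\min\{\alpha,1,2/e\}$. We claim that $\alpha'\ge\eps$. Indeed, if $e\ge3$, the function $A(E,\cdot)$ takes no value in $(2/e,1]$ on $\Omega$. Convex combinations of $B$ and $\Delta_-$ then show that $\eps\le A(E,B)\le2/e$.

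The class $M_u$ is nef for $-1\le u\le\alpha'$, and $e\le2/\alpha'$. Hence
$$I(E,\alpha')\le\frac6{\alpha'}\int_{-1}^{\alpha'}(1+u)\Big(4+\frac{2(1-u)}{\alpha'}\Big)du=8G(\alpha').$$
If $2/\alpha\in\bZ$, then $4/\alpha'$ is an integer, at least $4$. So Lemmas~\ref{lem:I}(2) and \ref{lem:lower} give assertion (1), and they give $I(E,\alpha)<V(\eps)$ when $2/\alpha\in\bZ$.

\medskip
{\bf Case (2)}: $\rho(S)=1$ and $(S,E)$ is plt.

Apply Lemma~\ref{lem:plt}. In assertion (2) we have $\alpha\le2\le2i$, so we can take $E'=E$ and $p=1$.

\medskip
{\bf Case (3)}: $\rho(S)=1$ and $(S,E)$ is not plt at some point $P$.

On the minimal resolution $\widetilde S$, let $C$ be the sum of the strict transform of $E$ and all exceptional curves. As $\widetilde S$ is rational,
$$h^1(\OO_C)\le h^0(K_{\widetilde S}+C)\le h^0(K_S+E)=0 .$$
So $C$ is a simple normal crossing forest of smooth rational curves. The different on $E$ has degree $2-d<2$, and its coefficient at $P$ is at least $1$. So $E$ contains at most one other singular point, where $(S,E)$ is plt. Let $n'\ge1$ be its order. Then $d\le1/n'$.

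The curves over $P$ do not form a chain met by $E$ at one end, as $(S,E)$ is not plt there. Starting from $E$, let $E'$ be the first of them that meets at least three other components of $C$. Let $Y\to S$ extract only $E'$, and put $\eta=\ord_{E'}(E)$. The strict transform $E_Y$ meets $E'$ at one toric point, of order $n\ge1$, and
$$E_Y\cdot E'=\frac1n,\qquad E'^2=-\frac1{n\eta},\qquad E^2=E_Y^2+\frac\eta n .$$
The curve $E'$ contains at least two further singular points of $Y$. Let $1+\delta$ be the sum of the coefficients of the different at these points. Each coefficient is at least $\frac12$, and it is at least $1$ where $(Y,E')$ is not plt. So $\delta\ge0$. Adjunction on $E'$ gives
\begin{equation}\label{eq:branch}
A(E',S,(1-u)E)=\eta(u-n\delta)\qquad(u\in\bR).
\end{equation}
By \eqref{eq:model} for $\Delta_*$, the pair $(S,\frac12E)$ is klt, so $n\delta<\frac12$. Hence there are exactly two further points, $(Y,E')$ is plt at both, and $\delta=1-\frac1{n_1}-\frac1{n_2}$, where $n_1,n_2\geq 2$ are their orders. Taking $u=1$ in \eqref{eq:branch} and using $A(E',S,0)\le1$, we get $\eta<2$. By \eqref{eq:model} and \eqref{eq:branch},
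\begin{equation}\label{eq:dom}
A(E',\Delta)\le\eta A(E,\Delta)\qquad\text{for all }\Delta\in\Omega .
\end{equation}

\begin{claim}\label{claim:r}
If $\delta=0$ or $E_Y^2\ge0$, then $r\le2$ or $r\le1/\eta$.
\end{claim}
\begin{proof}
Suppose that $\delta=0$, so that $n_1=n_2=2$. In the pullback of $E$ to $\widetilde S$, the two $(-2)$-curves over these points have coefficient $\eta/2$. The pullback has degree zero on $E'$ and on each curve of the chain from $E'$ to $E$. So, successively, all coefficients along this chain lie in $\eta\bZ$, including the coefficient $1$ of $E$. Hence $E^2\in\frac{\eta}{n'}\bZ$, and $r=d/E^2\le1/\eta$.

Suppose that $\delta>0$. Then $\delta\ge\frac16$, so $n\le2$. Modulo $\bZ$, the number $E_Y^2$ is a sum of two reduced fractions with denominators $n$ and $n'$. If $E_Y^2=0$, then $n=n'$ and $r\le1/\eta$. If $E_Y^2>0$, then $E^2>1/(nn')$ and $r<n\le2$.
\end{proof}

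If $r\le2$, then $6J(E)/\alpha\le8/\eps$, and \eqref{eq:small} applies. If $r\le1/\eta$, then $r\le A(E,B)/\eps$, by \eqref{eq:dom} for $B$. In this case assertion (1) follows from Lemmas~\ref{lem:I}(2)(4) and \ref{lem:lower}(3). When $\alpha\le2$, we also have $6J(E)/\alpha\le2r^2/\alpha\le4/\eps^2$, so $I(E,\alpha)<V(\eps)$.

By Claim~\ref{claim:r}, we may now assume that $\delta>0$ and $E_Y^2<0$. Contracting $E_Y$ gives a model $(S',E')$ of $E'$ with $\rho(S')=1$. The pair $(Y,E'+(1-n\delta)E_Y)$ is plt. By \eqref{eq:branch}, its log canonical divisor is the pullback of the anti-ample divisor $K_S+(1-n\delta)E$. So $(S',E')$ is plt and $-(K_{S'}+E')$ is ample. The two points of orders $n_1,n_2$ are not affected by the contraction.

By Lemma~\ref{lem:I}(3), $I(E,\alpha)\le I(E',\eta\alpha)$, and by \eqref{eq:dom}, $\eta\alpha\ge A(E',B)$. So Lemma~\ref{lem:plt} gives assertion (1). In assertion (2) we have $\eta\alpha<4$. So Lemma~\ref{lem:plt} shows that $(S',E')$ is standard, with $\{i,j\}=\{n_1,n_2\}$. In particular, $E$ is contracted to a smooth point $Q\in S'$.

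Put $p=\ord_E(E')$ and $N=ij-i-j$. Both are positive integers. For $\Delta\in\Omega$ write $u=A(E,\Delta)$, $u'=A(E',\Delta)$ and $\Delta_{S'}=(1-u')E'+\Delta'$. Then $\Delta'\ge0$ and $\Delta'\cdot E'=(i+j+u')/(ij)$. If $u'\le N$, this number is at most $1$, so $(S',E'+\Delta')$ is lc at $Q$ by inversion of adjunction. Thus
\begin{equation}\label{eq:p}
u'\le N\quad\Longrightarrow\quad u=A(E,S',E'+\Delta')+pu'\ge pu' .
\end{equation}

Suppose that $\alpha\le pN$. If some $\Delta$ had $u\le\alpha$ and $u'>N$, then a convex combination of $\Delta$ and $\Delta_-$ would have $u'=N$ and $u<pN$, contradicting \eqref{eq:p}. So $u\le\alpha$ implies $u'\le u/p$, which is assertion (2).

Suppose finally that $\alpha>pN$. Then $\alpha=2$, $p=1$ and $(i,j)=(2,3)$. The trace of $6E'\sim-K_{S'}$ on $S$ is $(1+r)E$, so $-r=A(E,S',E')-5\ge-4$. Hence $6J(E)/\alpha\le16$, and $I(E,\alpha)<V(\eps)$ by \eqref{eq:small}. \qed

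\section{The optimal upper bound of anti-canonical volumes}
We now turn to $3$-folds. Fix $0<\eps<1$ and an $\eps$-lc Fano $3$-fold $X$. Choose a general effective $\bQ$-divisor $B_X\sim_\bQ-K_X$ such that $(X,B_X)$ is $\eps$-lc.

\subsection{A reduction step}\label{subsec:red}
We recall the construction of \cite[Proposition~4.1]{JZ}. Run a $K$-MMP on a terminalization of $X$ to get a Mori fiber space $W\to T$. The base is rationally connected. If it is a surface, it has Du Val singularities \cite[Theorem~1.2.7]{MP}, and we run a $K$-MMP on it too. This gives a morphism $f\colon W\to Z$ with connected fibers, of one of three kinds:
\begin{enumerate}
\item[(a)] $Z$ is a point, and $W$ is a $\bQ$-factorial terminal Fano $3$-fold with $\rho(W)=1$;
\item[(b)] $Z=\bP^1$;
\item[(c)] $Z$ is a Du Val del Pezzo surface with $\rho(Z)=1$, and a general fiber of $f$ is $\bP^1$.
\end{enumerate}
In every case $W$ is terminal, $\bQ$-factorial and of Fano type. Every prime divisor $E$ on $W$ has $A(E,X,0)\le1$. So effective anti-canonical $\bQ$-divisors on $X$ have effective traces on $W$, and $(-K_X)^3\le\Vol(W,-K_W)$.

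\subsection{Pencils and the equality case}
Let $X\dashrightarrow\bP^1$ be a dominant rational map with irreducible general fiber. Take a resolution $\pi\colon\tX\to X$ on which it is a morphism, and let $\tF$, $\tF_2$ be two general fibers. Write $L=\pi^*(-K_X)$ and $K_{\tX}+\Lambda=\pi^*K_X$. For rational $s\ge0$ put
$$\cD_s=\{(\Lambda+D)|_{\tF}\mid 0\le D\sim_\bQ L-s\tF,\ \tF\not\subset\operatorname{Supp}D\}.$$
Every $\Delta\in\cD_s$ satisfies $K_{\tF}+\Delta\sim_\bQ0$. The element $B\in\cD_0$ defined by $\pi^*B_X$ is $\eps$-lc.

\begin{prop}\label{prop:toric}
Let $(S,E)=(\bP(1,i,j),\{z_0=0\})$ with $i\le j$ coprime. Suppose that there are a birational map $\tF\dashrightarrow S$ and a positive integer $g$ such that
\begin{equation}\label{eq:datum}
\Delta_S\ge\Big(1-\frac{2-s}g\Big)E\qquad\text{for all }s\text{ and all }\Delta\in\cD_s .
\end{equation}
Put $(a,b)=(gi,gj)$. Then $(a,b)$ is admissible and $(-K_X)^3\le\Psi(a,b)$. If equality holds, then $X\simeq\bP(1,1,a,b)$.
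\end{prop}
\begin{proof}
By \eqref{eq:datum} for $B$, the sub-pair $(S,(1-\frac2g)E)$ is $\eps$-lc. So $(a,b)$ is admissible by Lemma~\ref{lem:adm}. We have $-K_S-(1-\frac{2-s}{g})E\equiv\frac{h-s}{g}E$. So \eqref{eq:datum} bounds $\Vol_{\tX|\tF}(L-s\tF)$ by $(h-s)^2/(ab)$ for $s\le h$, and by $0$ for $s>h$. Then \eqref{eq:slice} gives $(-K_X)^3\le h^3/(ab)$.

Suppose that equality holds. Then $L-h\tF$ is pseudo-effective and $L^2\cdot\tF=h^2/(ab)$. Put $F_1=\pi(\tF)$ and $F_2=\pi(\tF_2)$. Passing to a small $\bQ$-factorialization, we see that $-K_X-hF_1$ is $\bQ$-linearly equivalent to an effective divisor. Its intersection with $(-K_X)^2$ is zero. Hence $-K_X\sim_\bQ hF_1$, and $F_1$ is $\bQ$-Cartier and ample.

Next we identify the normalization of $F_1$. Let $\Lambda_S$ be the divisor on $S$ obtained from $(\tF,\Lambda|_{\tF})$ by crepant pullback to a common resolution and pushforward. Since $L$ is semi-ample, \eqref{eq:datum} with $s=0$ gives $\Lambda_S\ge(1-\frac2g)E$. On the common resolution, let $L'$ be the pullback of $L|_{\tF}=-(K_{\tF}+\Lambda|_{\tF})$, and let $M$ be the pullback of $-(K_S+(1-\frac2g)E)$. The negativity lemma gives $M-L'\ge0$. Both $M$ and $L'$ are nef with square $h^2/(ab)$, so $M-L'$ is orthogonal to both. By the Hodge index theorem, $M=L'$. It follows that $S$ is the normalization of $F_1$, and that $\Lambda_S=(1-\frac2g)E$.

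Put $\Gamma=F_2|_S$, so that $\Gamma\equiv\frac1gE$. Applying \eqref{eq:datum} to $s=h$ and $D=h(\pi^*F_2-\tF_2)$ gives $\Gamma\ge\frac1gE$. So $\Gamma=\frac1gE$. Since $\pi^*F_1-\tF=\pi^*F_2-\tF_2$, the different of $(X,F_1)$ on $S$ is
$$\Lambda_S+\Gamma=(1-\tfrac1g)E .$$
By inversion of adjunction $(X,F_1)$ is plt, and so $F_1=S$.

Finally, $H^0(S,\lfloor m\Gamma\rfloor)$ consists of the polynomials on $S\setminus E=\mathbb{A}^2$ of degree at most $m$ for the weights $(a,b)$. The direct sum of these spaces is a polynomial ring with generators of degrees $1,a,b$. Lemma~\ref{lem:cone} gives $X\simeq\bP(1,1,a,b)$.
\end{proof}

\subsection{Proof of Theorem~\ref{mainthm}}
We treat cases (b) and (c) of \S\ref{subsec:red} in turn.

\begin{prop}\label{prop:b}
In case (b), either $(-K_X)^3<V(\eps)$, or the pencil defined by $f$ satisfies the hypothesis of Proposition~\ref{prop:toric}.
\end{prop}
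\begin{proof}
Let $F$ be the fiber of $f$ corresponding to $\tF$. It is smooth, and taking traces on $F$ identifies each $\cD_s$ with a subset of $\Omega$. So we are in the setting of Section~\ref{sec:surface}. If $L-2\tF$ is not big, then $(-K_X)^3\le6v_0<V(\eps)$ by \eqref{eq:slice}. Assume from now on that it is big.

Suppose that a divisor $E$ over $F$ and numbers $\mu,c>0$ satisfy $A(E,\Delta)\le\mu(c-s)$ for all $s$ and all $\Delta\in\cD_s$. Then $\mu c\ge A(E,B)$, and \eqref{eq:slice} gives
\begin{equation}\label{eq:key}
(-K_X)^3\le3\int_0^\infty v_E(\mu(c-s))\,ds=\frac c2\,I(E,\mu c).
\end{equation}

{\bf Case (1)}: no member of $\cD_{3/2}$ is klt.

The section ring of $L-\frac32\tF$ is that of $-K_X-\frac32\pi(\tF)$, so it is finitely generated. Hence, on a suitable log resolution of $(F,B)$, there is a $\bQ$-divisor $\Delta_{\rm fix}$ with two properties. The trace of every member of $\cD_{3/2}$ is at least $\Delta_{\rm fix}$. The trace of some member $\Delta_0$ is $\Delta_{\rm fix}+\frac1mH$, where $m\ge2$ and $H$ is general in a free linear system. We may assume that the traces of $B$ and $\Delta_0$ are supported on one simple normal crossing divisor.

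Let $t\in(0,1]$ be maximal such that $(1-t)B+t\Delta_0$ is lc, and let $E$ be a curve of coefficient $1$ in its trace. Then $E$ is not a component of $H$, and $A(E,\Delta_0)\le0$. So $A(E,\Delta)\le0$ for all $\Delta\in\cD_{3/2}$. Decreasing $t$ slightly gives a klt member $\Delta_*\in\Omega$ with $A(E,\Delta_*)\le\frac12$.

The function $\psi(s)=\sup_{\Delta\in\cD_s}A(E,\Delta)$ is concave on the interval of rational $s$ where $\cD_s\neq\emptyset$. This interval contains $0$ and $2$, and $\psi(0)>0\ge\psi(\frac32)$. A supporting line at $\frac32$ gives $\psi(s)\le\mu(\frac32-s)$ for some $\mu>0$. By \eqref{eq:key} and Theorem~\ref{thm:surface}(1),
$$(-K_X)^3\le\tfrac34I(E,\tfrac32\mu)<V(\eps).$$

{\bf Case (2)}: some $\Delta_*\in\cD_{3/2}$ is klt.

\begin{claim}\label{claim:g}
There are a prime divisor $E$ over $F$ and a positive integer $g$ such that $A(E,\Delta)\le(2-s)/g$ for all $s$ and all $\Delta\in\cD_s$.
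\end{claim}

Assume the claim for now. Then $A(E,\Delta_*)\le\frac12$, and $(-K_X)^3\le I(E,2/g)$ by \eqref{eq:key}. If $(-K_X)^3\ge V(\eps)$, Theorem~\ref{thm:surface}(2) gives a divisor $E'$ with a standard model such that $A(E',\Delta)\le(2-s)/(gp)$ for all $\Delta\in\cD_s$. By \eqref{eq:model}, this implies \eqref{eq:datum} with $gp$ in place of $g$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:g}]
The divisor $-K_W-2F$ is big. Run an MMP for it to get a model $Y$, and let $Y'\to Y$ be a terminalization. These models do not depend on the chosen fibers. So we may assume that $\tX$ dominates them, and that $\tF$, $\tF_2$ are general with respect to them. On $Y$ and on $Y'$, denote the images of these two fibers by $F_1$ and $F_2$.

The variety $Y$ is klt and $-(K_Y+F_1+F_2)$ is nef and big. By the connectedness theorem, $F_1$ and $F_2$ meet on $Y$. As they are $\bQ$-Cartier, their intersection contains a curve $\Gamma$.

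Let $\Delta=(\Lambda+D)|_{\tF}\in\cD_s$. The trace of $\Lambda+D+s\tF_2$ is effective on $W$, hence on $Y$, hence on $Y'$. Write it on $Y'$ as $D'+sF_2$. Then $D'\ge0$, and $F_1$ is not a component of $D'$. By adjunction for $\tF+\Lambda+D+(s-1)\tF_2$, the trace of $\Delta$ on the normalization of $F_1\subset Y'$ is the different of $D'+(s-1)F_2$.

Suppose first that $F_1$ and $F_2$ meet on $Y'$. They meet along a curve, and the terminal $3$-fold $Y'$ is smooth at its generic point. Let $E$ be a curve above it on the normalization of $F_1$. Let $\kappa\ge0$ and $\nu\ge1$ be the coefficients of $E$ in the conductor and in the pullback of $F_2$. Both are integers, and
$$1-A(E,\Delta)\ge\kappa+(s-1)\nu .$$
For $\Delta_*$ this gives $\kappa+\nu/2<1$. So $\kappa=0$ and $\nu=1$, and the claim holds with $g=1$.

Suppose next that $F_1$ and $F_2$ are disjoint on $Y'$. Then they are general fibers of a morphism $Y'\to\bP^1$. The fiber of $Y'\to Y$ over a general point of $\Gamma$ is a connected curve meeting both. So it has a component $C$ with $F_2\cdot C\ge1$. Let $E_1$ be the exceptional prime divisor swept out by these curves.

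We may assume that $C$ lies on the pullback $H$ of a general hyperplane section of $Y$. The surface $H$ is smooth and avoids the singular points of $Y'$, and $H\cdot C=0$. The curve $E_1|_H$ is reduced and contractible, and its components are numerically equivalent to $C$ on $Y'$. So $g=-E_1\cdot C$ is a positive integer, and
$$(K_{Y'}+E_1)\cdot C\ge(K_H+C)\cdot C\ge-2 .$$
Let $1-u$ be the coefficient of $E_1$ in $D'$. A general $C$ lies in no other component of $D'$, so
$$0=(K_{Y'}+D'+sF_2)\cdot C\ge-2+gu+s .$$
Let $E$ be a component of $E_1\cap F_1$. The trace of $\Delta$ on $F_1$ is $D'|_{F_1}$, so $A(E,\Delta)\le u\le(2-s)/g$.
\end{proof}

\begin{prop}\label{prop:c}
In case (c), either $(-K_X)^3<V(\eps)$, or some pencil satisfies the hypothesis of Proposition~\ref{prop:toric}.
\end{prop}
\begin{proof}
By the classification of Du Val del Pezzo surfaces of Picard rank one \cite{MZ}, either $Z\simeq\bP^2$, or $Z\simeq\bP(1,1,2)$, or $K_Z^2\le6$.

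Suppose that $Z\simeq\bP^2$. Take the pencil of lines through a general point $z$. Let $F$ be the preimage of a general member, and put $E=f^{-1}(z)\subset F$. The members of the pencil on $W$ meet transversally along $E$. So adjunction, as in the previous proof, gives $\Delta_F\ge(s-1)E$ for $\Delta\in\cD_s$. Contract $F$ over the line to a Hirzebruch surface $\mathbb{F}_e$. If $e=0$, then \eqref{eq:slice} gives $(-K_X)^3\le3\int_0^34(3-s)\,ds=54$. If $e\ge1$, contracting the negative section gives \eqref{eq:datum} with $S=\bP(1,1,e)$ and $g=1$.

Suppose that $Z\not\simeq\bP^2$. Let $C$ be a general member of $|\OO(2)|$ if $Z\simeq\bP(1,1,2)$, and of any very ample linear system otherwise. Put $\gamma=-K_Z\cdot C$, so that $\gamma^2=K_Z^2\cdot C^2$. The surface $T=f^{-1}(C)$ is smooth. Contract it to a $\bP^1$-bundle over $C$, with fiber $\ell$ and minimal section $\sigma$, and write $\sigma^2=-e$.

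The pushforward of $(-K_W-sT)|_T$ has class $2\sigma+(e+y)\ell$, where $y=\gamma-sC^2$. The volume of this class is $4y$ if $y\ge\max\{e,0\}$, it is $(e+y)^2/e$ if $|y|<e$, and it is $0$ otherwise. So \eqref{eq:slice} gives
$$\Vol(W,-K_W)\le\begin{cases}8K_Z^2\le64&\text{if }e\le\gamma,\\ K_Z^2\,G(\gamma/e)&\text{if }e>\gamma.\end{cases}$$
In the second case, restrict the trace of $B_X$ to $T$ and push it forward. The result is an effective divisor of class $2\sigma+(e+\gamma)\ell$, whose coefficient along $\sigma$ is at most $1-\eps$. Intersecting with $\sigma$ gives $\gamma/e\ge\eps$. If $K_Z^2\le6$, we conclude by Lemma~\ref{lem:lower}(1). If $Z\simeq\bP(1,1,2)$, then $K_Z^2=8$ and $\gamma=4$, and we conclude by Lemma~\ref{lem:lower}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Lemma~\ref{lem:mink}, only finitely many integer pairs are admissible for a given $\eps$. So the admissible integer pairs for $\eps=1$ are the same as those for $\eps$ slightly less than $1$, and we may assume that $\eps<1$.

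In case (a), $(-K_X)^3\le(-K_W)^3\le64$ by \cite{Nam} and \cite{Prok07}. In cases (b) and (c), suppose that $(-K_X)^3\ge V(\eps)$. By Propositions~\ref{prop:b}, \ref{prop:c} and \ref{prop:toric}, there is an admissible integer pair $(a,b)$ with
$$V(\eps)\le(-K_X)^3\le\Psi(a,b)\le V(\eps).$$
So equality holds throughout, and $X\simeq\bP(1,1,a,b)$. Conversely, each maximizing pair gives an $\eps$-lc Fano $3$-fold of volume $V(\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FT}]
Let $X$ be of $\eps$-Fano type. Adding a general ample divisor to the boundary gives an $\eps'$-lc pair $(X,B')$ with $K_X+B'\sim_\bR0$, for some $\eps<\eps'<1$. The ample model $X'$ of $-K_X$ is a birational contraction of $X$. So it is an $\eps'$-lc Fano $3$-fold, and $\Vol(X,-K_X)=(-K_{X'})^3\le V(\eps')$.

The number $V(\eps')$ is the volume of one of the finitely many $\eps$-klt spaces $\bP(1,1,a,b)$, and each of them is of $\eps$-Fano type. This proves the first assertion. The second follows from Proposition~\ref{prop:size}, since $2(\frac43)^2(\frac{13}9)^2<7.5$.
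\end{proof}

\begin{thebibliography}{99}
\bibitem{Ambro} F.~Ambro, \emph{Variation of log canonical thresholds in linear systems}, Int. Math. Res. Not. (2016); arXiv:1411.2770.
\bibitem{Averkov} G.~Averkov, \emph{On the size of lattice simplices with a single interior lattice point}, SIAM J. Discrete Math. 26 (2012).
\bibitem{BDY} P.~Bie, P.~Du, Z.~Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.
\bibitem{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
\bibitem{Bir22} C.~Birkar, \emph{Anticanonical volumes of Fano 4-folds}, preprint, 2022.
\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{Fujita} K.~Fujita, \emph{Uniform K-stability and plt blowups of log Fano pairs}, Kyoto J. Math. 59 (2019).
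\bibitem{HW} C.~Hacon, J.~Witaszek, \emph{On the rationality of Kawamata log terminal singularities in positive characteristic}, arXiv:1706.03204.
\bibitem{Jiang13} C.~Jiang, \emph{Bounding the volumes of singular weak log del Pezzo surfaces}, Internat. J. Math. 24 (2013).
\bibitem{Jiang21} C.~Jiang, \emph{Boundedness of anti-canonical volumes of singular log Fano threefolds}, Comm. Anal. Geom. 29 (2021).
\bibitem{JLL} C.~Jiang, H.~Liu, J.~Liu, \emph{Optimal upper bound for degrees of canonical Fano threefolds of Picard number one}, arXiv:2501.16632.
\bibitem{JZZ} C.~Jiang, T.~Zhang, Y.~Zou, \emph{A canonical Fano threefold has degree $\le72$}, arXiv:2510.06856.
\bibitem{JZ21} C.~Jiang, Y.~Zou, \emph{An effective upper bound for anti-canonical volumes of canonical $\bQ$-Fano threefolds}, arXiv:2107.01037.
\bibitem{JZ} C.~Jiang, Y.~Zou, \emph{An effective upper bound for anti-canonical volumes of singular Fano threefolds}, arXiv preprint, April 2023.
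\bibitem{Kol92} J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque 211 (1992).
\bibitem{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{Lai16} C.-J.~Lai, \emph{Bounding the volumes of singular Fano threefolds}, arXiv:1204.2593.
\bibitem{LM} R.~Lazarsfeld, M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{MZ} M.~Miyanishi, D.-Q.~Zhang, \emph{Gorenstein log del Pezzo surfaces of rank one}, J. Algebra 118 (1988).
\bibitem{MP} S.~Mori, Yu.~Prokhorov, \emph{On $\bQ$-conic bundles}, Publ. Res. Inst. Math. Sci. 44 (2008).
\bibitem{Nam} Y.~Namikawa, \emph{Smoothing Fano 3-folds}, J. Algebraic Geom. 6 (1997).
\bibitem{Prok05} Yu.~Prokhorov, \emph{On the degree of Fano threefolds with canonical Gorenstein singularities}, Sb. Math. 196 (2005).
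\bibitem{Prok07} Yu.~Prokhorov, \emph{The degree of $\bQ$-Fano threefolds}, Sb. Math. 198 (2007).
\bibitem{Zou} Y.~Zou, \emph{Optimal upper bounds for anti-canonical volumes of singular toric Fano varieties}, arXiv:2407.19870.
\end{thebibliography}

\end{document}
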